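\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\avg}{\operatorname{avg}}

\begin{document}
\title{Efficient Exact Recovery at the Information-Theoretic Limit on Every Measurement Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two hidden groups are to be recovered from noisy measurements on the edges of a graph. Efficient algorithms are known to reach the information-theoretic limit when the graph is random or has a special geometry. On a general graph, maximum likelihood (ML) estimation is Max-Cut, and known efficient methods need expansion or give only approximate recovery. We show that there is no computational barrier on \emph{any} graph. For every fixed $\delta>0$ we give a polynomial-time algorithm whose error probability, for every graph and every hidden partition, is at most a constant times that of ML on data with an extra fraction $\delta$ of noise, plus a vanishing term. The weight distributions may be arbitrary and may vary between edges, provided that the two distributions on each edge are a fixed distance apart. In particular, every family of cut codes can be decoded efficiently at all noise levels below its ML threshold. We also show that the result cannot be extended to hyperedges of size three or more, or to three or more groups, unless $\mathsf{NP}=\mathsf{RP}$. This determines exactly when the weighted stochastic block model is free of a computational barrier on all measurement patterns.
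\end{abstract}

\section{Introduction}

\IEEEPARstart{M}{any} clustering problems come with noisy similarity measurements on some pairs or tuples of objects. Which tuples are measured is often decided by physical proximity or by a sequencing device, and not by the analyst.

Ahn, Lee and Suh~\cite{ALS} studied this problem in the weighted stochastic block model (SBM), with $k$ groups and hyperedges of size $d$. For a censored model in which hyperedges are sampled at random, they proved that spectral clustering followed by local refinement attains the information-theoretic limit of exact recovery. The same conclusion is known for several other measurement patterns. Each of these results first computes the limit for one family of patterns, and then designs an algorithm that exploits the randomness or geometry of that family.

This leaves a basic question open. \emph{Is the absence of a computational barrier a feature of these families, or does it hold for every measurement pattern?} A general pattern can mix dense parts, expanders, bottlenecks and long thin chains at many scales. ML estimation on such patterns is NP-hard in the worst case, even for $d=k=2$.

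We answer the question for all $d$ and $k$. Sharp thresholds are stated with a slack $1+\epsilon$, and our analogue of this slack is to compare with ML on slightly noisier data. Let $p_\delta$ be the error probability of ML when each measurement reports on the wrong relation with an additional probability $\delta$.

{\bf Our contributions:} We propose an algorithm called \emph{Iterated Contraction} (IC) and prove the following.
\begin{itemize}
\item \emph{No barrier for $d=k=2$:} For every fixed $\delta>0$, IC runs in polynomial time. On every graph with $n$ nodes and for every hidden partition, it errs with probability $O(p_\delta+1/\log^2 n)$.
\item \emph{A barrier in all other cases:} If $d\ge3$ or $k\ge3$, no polynomial-time algorithm has such a guarantee unless $\mathsf{NP}=\mathsf{RP}$.
\end{itemize}
The first statement is the main result. To our knowledge, no efficient algorithm was known to come even within a constant factor of the limit on all graphs. The degree of our polynomial depends on $\delta$ and is very large, so the result concerns computational complexity and not practice.

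\begin{table}[t]
\caption{Recovery of two groups from pairwise measurements.}
\centering\scriptsize
\begin{tabular}{c||c|c|c}
\hline
& Measurement graph & Efficient & Guarantee\\ \hline
\cite{HWX,Ban,ALS} & random & yes & exact, sharp\\
\cite{CKST,GNW} & rings, grids, geometric & yes & exact, sharp\\
\cite{ABBS,BH} & good expansion & yes & exact, not sharp\\
\cite{CSG} & arbitrary & no & exact, cut bounds\\
\cite{KMM,MMV15,GHKM} & arbitrary & yes & approximate\\ \hline
\textbf{Ours} & arbitrary & yes & exact, sharp\\ \hline
\end{tabular}
\end{table}

\subsection{Related work}

\subsubsection{Random and geometric graphs}
Abbe et al.~\cite{ABBS} studied censored measurements on Erd\H{o}s--R\'enyi graphs, and a semidefinite program (SDP) attains the limit there~\cite{HWX,Ban}. Chen et al.~\cite{CKST} attain it on rings, lines, grids and small-world graphs. Gaudio, Niu and Wei~\cite{GNW} do so in a geometric block model.

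\subsubsection{Arbitrary graphs}
The closest earlier work is by Chen, Suh and Goldsmith~\cite{CSG}. They bound the limit on general graphs in terms of cuts, using ML. Efficient exact recovery is known under conditions on the spectral gap or the Cheeger constant~\cite{ABBS,BH}. Approximate solutions on arbitrary graphs with random noise are obtained in~\cite{KMM,MMV15}. Guruswami et al.~\cite{GHKM} use an expander decomposition to identify the corrupted measurements on all but a vanishing fraction of the edges, given $n\,\mathrm{polylog}\,n$ edges.

\subsubsection{Hypergraphs}
Since~\cite{ALS}, exact recovery has been settled for general hypergraph block models~\cite{ZT,DW}, and the Kesten--Stigum bound for detection has been attained~\cite{SZ,FSZ}. In these works, all tuples with the same labels are statistically equivalent.

\subsubsection{Origins of the tools}
We use Grothendieck's inequality as in~\cite{GV}, and the Lipschitz property of convex least squares as in~\cite{Cha}. Lemma~\ref{lem:split} is a form of data fission~\cite{LDWR} and replaces the sample splitting of~\cite{ALS}. Our notion of stability is that of Bilu and Linial~\cite{BL} with a factor just above one. Worst-case algorithms for stable Max-Cut need a factor that grows with $n$~\cite{MMV14}. Contracting pairs that are forced by local inequalities is known as partial optimality~\cite{LKA}. We also use ball growing and short flows in expanders~\cite{LR}, expander decomposition~\cite{KVV}, and Haussler's packing bound~\cite{Hau}.

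\subsection{Paper organization}
Sec.~\ref{sec:model} defines the model, Sec.~\ref{sec:main} gives the algorithm and the results, and Sec.~\ref{sec:pf} proves them. Sec.~\ref{sec:dis} discusses extensions and sharpness, Sec.~\ref{sec:app} gives an application, and Sec.~\ref{sec:con} lists open problems. The lemmas are proved in the appendices.

\subsection{Notations}
Graphs may have parallel edges but no loops. We write $E(S,S')$ for the set of edges between disjoint node sets $S$ and $S'$, and $\partial S$ for the set of edges leaving $S$. For a labeling $y$ with values in $\{\pm1\}$ and an edge $e=uv$, let $y_e=y_uy_v$. The labeling $y\oplus S$ is $y$ with the signs on $S$ reversed. Logarithms are natural.

\section{The weighted stochastic block model on a graph}\label{sec:model}

\subsubsection{Model}
Fix $\tau\in(0,1]$.

\begin{definition}
Let $G=([n],E)$ be any graph and let $x\in\{\pm1\}^n$ be the hidden partition. Each edge $e$ has two known distributions $P_e^{+}$ and $P_e^{-}$ at total variation distance at least $\tau$. We observe $G$ and independent weights $W_e\sim P_e^{x_e}$.
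\end{definition}

We assume that sampling from $P_e^\pm$ and evaluating their likelihood ratio take unit time.

\begin{definition}
For $\delta\in(0,1/2)$, the \emph{$\delta$-noisier model} replaces $P_e^\sigma$ by
$P^\sigma_{e,\delta}=(1-\delta)P_e^\sigma+\delta P_e^{-\sigma}$.
\end{definition}

\begin{example}[The censored block model]\label{ex:cbm}
Here $W_e=x_e$ with probability $1-\vartheta$ and $W_e=-x_e$ otherwise, where $\vartheta<1/2$. The $\delta$-noisier model has flip probability $\vartheta+\delta(1-2\vartheta)$.
\end{example}

\subsubsection{Performance metric}
An estimator errs if its output is not $\pm x$. It is \emph{strongly consistent} if its error probability tends to zero. Let $p_\delta(G,x)$ be the probability, in the $\delta$-noisier model, that some $y\ne\pm x$ is at least as likely as $x$. This is the error probability of ML with ties counted as errors. For uniformly random $x$, ML is optimal, and a tie forces a conditional error probability of at least $1/2$. Hence every estimator in that model errs with probability at least $\frac12\ex_x\,p_\delta(G,x)$.

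\section{Main results}\label{sec:main}

Fix $\tau$ and $\delta$. Unless stated otherwise, constants depend only on these two numbers. Set
\begin{gather*}
\theta=\frac{\delta\tau}{3},\qquad \Lambda=\log\frac1\delta,\qquad c_0=\frac{1}{4\log(1/(\delta\tau))},\\
\gamma=\frac{\delta(1-2\delta)^2\tau^2}{2-\delta}.
\end{gather*}

\subsection{Splitting the measurements}
IC first turns each weight into two independent observations. One is almost as informative as the original and the other is weak.

\begin{lemma}\label{lem:split}
From $W_e$ one can generate a pair $(W'_e,t_e)$ whose entries are independent given $x$, with $W_e'\sim P^{x_e}_{e,\delta/2}$, $t_e\in\{\pm1\}$ and $\ex\, t_e=\theta x_e$.
\end{lemma}
\begin{IEEEproof}See Appendix~\ref{app:split}.\end{IEEEproof}

We call $t_e$ the \emph{bit} of $e$. The \emph{score} of $e$ is
\[
a_e=\log\frac{dP^+_{e,\delta}}{dP^-_{e,\delta}}(W'_e)\in[-\Lambda,\Lambda].
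\]
For a labeling $y$ and an edge set $F$, write $a_y(F)=\sum_{e\in F}a_ey_e$. The scores are \emph{stable} if
\begin{equation}\label{eq:stable}
a_x(\partial S)\ge\gamma|\partial S|\quad\text{for all node sets }S.
\end{equation}

\subsection{Iterated Contraction}
IC maintains a graph $H$ whose nodes are sets of original nodes with known relative labels. Each set has a representative. The score and the bit of an edge are multiplied by the labels of its endpoints relative to their representatives, and loops are dropped. If the relative labels are correct, then $H$ is an instance of the same problem, and we keep the symbol $x$ for its labels. Every cut of $H$ is a cut of $G$, so $H$ inherits~\eqref{eq:stable}.

Each step estimates one product $x_ux_v$ and merges $u$ with $v$. One of the three rules for doing so uses the following notion.

\begin{definition}[Forced pairs]\label{def:forced}
Let $A$ be a node set of $H$. For $S\subseteq A$, let $\nu(S)$ be the number of edges from $S$ to nodes outside $A$. A labeling $y$ of $A$ is \emph{consistent} if
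\[
a_y(E(S,A\setminus S))+\Lambda\nu(S)\ge\gamma|\partial S|\quad\text{for all }S\subseteq A .
\]
Two distinct nodes $u,v\in A$ are \emph{forced by $A$} if consistent labelings exist and all of them give the same value $y_uy_v$.
\end{definition}

Under~\eqref{eq:stable} the true labeling is consistent, so a forced value is correct. Alg.~\ref{alg} lists the rules. Their details, and the constants $N_0,C_1,s'$, are given in Sec.~\ref{sec:step}.

\begin{algorithm}[t]
\caption{IC}\label{alg}
\begin{algorithmic}[1]
\State Compute the scores and the bits. Set $H=G$.
\While{$H$ has $N>\max\{N_0,\log_2 n\}$ nodes}
\State If $H$ has at least $C_1N\log N$ edges, estimate one product from the bits.
\State Otherwise, if a set of at most $s'$ nodes forces a pair, take that pair and its forced value.
\State Otherwise, choose a pair, label its surroundings roughly from the bits, and correct the labels with the scores.
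\State Merge the pair.
\EndWhile
\State Maximize $a_y(E(H))$ by exhaustive search, and undo the merges.
\end{algorithmic}
\end{algorithm}

\subsection{Theoretical guarantees}

\begin{theorem}\label{thm:main}
For all $\tau\in(0,1]$ and $\delta\in(0,1/2)$ there is a constant $C$ such that, for every graph $G$ on $n\ge2$ nodes and every $x$, IC runs in time $(n+|E|)^C$ and
\[
\Pr(\text{IC errs})\le C\,p_\delta(G,x)+\frac{C}{\log^2 n}.
\]
\end{theorem}
\begin{IEEEproof}See Sec.~\ref{sec:pfmain}.\end{IEEEproof}

\begin{corollary}[No computational barrier]
Let $G_n$ be any sequence of graphs and let $x$ be uniformly random. If some estimator, of any complexity, is strongly consistent in the $\delta$-noisier model, then IC is strongly consistent in the original model.
\end{corollary}
\begin{IEEEproof}The hypothesis implies $\ex_x\,p_\delta(G_n,x)\to0$.\end{IEEEproof}

\begin{corollary}[Explicit conditions]\label{cor:cuts}
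Suppose that all edges share one pair $P^\pm$, with $I=-\log\int\sqrt{dP^+dP^-}\in(0,\infty)$. Fix $\epsilon\in(0,1)$. For small enough $\delta$, IC is strongly consistent for every $x$ under either of the following conditions:
\begin{enumerate}
\item $\sum_S e^{-(1-\epsilon)I|\partial S|}\to0$, where $S$ ranges over the nonempty proper subsets of $[n]$;
\item the minimum cut size $\lambda$ satisfies $I\lambda\ge(2+\epsilon)\log n$.
\end{enumerate}
\end{corollary}
\begin{IEEEproof}
Let $I_\delta$ be the analogue of $I$ in the $\delta$-noisier model, so that $I_\delta\to I$ as $\delta\to0$. The Chernoff bound gives $p_\delta\le\sum_Se^{-I_\delta|\partial S|}$, which proves 1). There are $O(n^{2\alpha})$ cuts of size at most $\alpha\lambda$~\cite{KS}. Under 2), the sum is therefore $O(n^2e^{-I_\delta\lambda})=o(1)$.
\end{IEEEproof}

For general $d$ and $k$, the model is defined on a $d$-uniform hypergraph, with repeated edges allowed. As in~\cite{ALS}, an edge is \emph{homogeneous} if all its nodes are in one group. It then has weight law $P^+$, and otherwise it has weight law $P^-$. The quantity $p_\delta$ is defined as before, with partitions compared up to renaming of the groups.

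\begin{theorem}\label{thm:hard}
Let $d,k\ge2$ with $(d,k)\ne(2,2)$. Let $P^\pm$ be distinct Bernoulli laws with rational means, and let $\delta\in(0,1/2)$. Suppose that a randomized polynomial-time algorithm finds the hidden partition with probability at least $1/2$ on all large instances with $p_\delta\le1/n$. Then $\mathsf{NP}=\mathsf{RP}$.
\end{theorem}
\begin{IEEEproof}See Sec.~\ref{sec:pfhard}.\end{IEEEproof}

\section{Proofs}\label{sec:pf}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:pfmain}
The proof never computes the information-theoretic limit. It extracts two properties from the success of ML (Lemma~\ref{lem:ml}) and shows that they always allow one more correct merge (Proposition~\ref{prop:step}).

Call a graph on $N$ nodes \emph{well connected} if it is connected and has no $\lceil\sqrt N\rceil$ disjoint nonempty node sets $S$ with $|\partial S|<c_0\log N$.

\begin{lemma}\label{lem:ml}
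(a) The scores fail to be stable with probability $O(p_\delta(G,x))$.
(b) If $p_\delta(G,x)\le1/2$, then every graph obtained from $G$ by merging nodes is well connected, provided that it has at least a certain constant number of nodes.
\end{lemma}
\begin{IEEEproof}See Appendix~\ref{app:split}.\end{IEEEproof}

\begin{proposition}\label{prop:step}
There are a constant $N_0$ and a polynomial-time procedure with the following property. Let $H$ be a fixed well-connected graph on $N\ge N_0$ nodes, with fixed stable scores and with independent bits of mean $\theta x_e$. The procedure chooses two distinct nodes $u,v$ without reading the bits. It then outputs $x_ux_v$ with probability at least $1-3N^{-3}$.
\end{proposition}

We may assume $p_\delta(G,x)\le1/2$. Consider the \emph{ideal run} of IC, in which every merge uses the true product. Its sequence of merges depends only on $G$, $x$, the scores and the coins used to choose the pairs. All of these are independent of the bits. Condition on them, and suppose that the scores are stable. Then Proposition~\ref{prop:step} applies to every step of the ideal run. Some step produces a wrong estimate with probability at most
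\[
\sum_{N>\log_2n}3N^{-3}=O(1/\log^2n).
\]
If none does, the actual run equals the ideal run. The final search then returns $\pm x$, because
$a_x(E(H))-a_{x\oplus S}(E(H))=2a_x(\partial S)>0$
for every nonempty proper $S$. This search examines $O(n)$ labelings. Adding the bound of Lemma~\ref{lem:ml}(a) completes the proof. \hfill$\blacksquare$

\subsection{Proof of Proposition~\ref{prop:step}}\label{sec:step}
We begin with an outline. If $H$ is dense, the bits alone determine some product. Otherwise we cut $H$ into pieces along small cuts. If there are many pieces, then one of them has bounded size and a small boundary, and it forces a pair. If there are few pieces, then the bits label the surroundings of a typical pair with only $O(1)$ errors, and the scores remove these errors.

Let $m$ be the number of edges of $H$ and put $\ell=\log N$. Define
\[
\size(v)=\lceil\deg(v)/\ell\rceil,\qquad \size(S)=\sum_{v\in S}\size(v).
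\]
All but $\sqrt N$ nodes have degree at least $c_0\ell$, so $m\ge c_0N\ell/4$. Throughout, $N$ is larger than a constant $N_0$ that is fixed last.

We need three lemmas. The first gives edge estimates whose errors have product-type tails.

\begin{lemma}\label{lem:tree}
For every $\eta\in(0,1)$ there are $D,c>0$, depending only on $\eta$ and $\theta$, such that the following holds when $m\ge3DN$. Without reading the bits, and except with probability $N^{-3}$, one can find in polynomial time
\begin{itemize}
\item a partition of the nodes into \emph{clusters}, with at most $\eta m$ edges between clusters, and
\item a spanning tree of each cluster, of depth at most $\ell/c$.
\end{itemize}
From the bits one can then compute estimates $z_f$ of $x_f$ for the tree edges $f$, such that every set $J$ of tree edges satisfies
\[
\Pr(z_f\ne x_f\text{ for all }f\in J)\le\exp(-c|J|m/N).
\]
\end{lemma}
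\begin{IEEEproof}See Appendix~\ref{app:tree}.\end{IEEEproof}

The second handles chains, in which no pair is well connected locally.

\begin{lemma}\label{lem:force}
For every $M\ge1$ there is a constant $s$ with the following property. Suppose that the scores are stable and that a node set $A$ satisfies $\size(A)\ge s$ and $|\partial A|\le17M\ell$. Suppose also that $|\partial S|\ge c_0\ell$ for every nonempty $S\subseteq A$. Then $A$ forces a pair.
\end{lemma}
\begin{IEEEproof}See Appendix~\ref{app:force}.\end{IEEEproof}

For the third, call a node set $U$ a \emph{$\phi$-expander} if $H[U]$ is connected and
$|E(S,U\setminus S)|\ge\phi\min\{\vol S,\vol(U\setminus S)\}$
for all $S\subseteq U$. Here $\vol$ is the sum of the degrees in $H[U]$.

\begin{lemma}\label{lem:flow}
Let $U$ be a $\phi$-expander with $\phi\le1$, and let $T_1,T_2\subseteq U$ be disjoint and nonempty. Suppose that every cut of $H[U]$ separating them has more than $M\ell$ edges. Then one can find in polynomial time $F=\lceil M\ell/2\rceil$ edge-disjoint paths from $T_1$ to $T_2$ in $H[U]$, of total length $O(F\phi^{-1}\log m)$.
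\end{lemma}
\begin{IEEEproof}See Appendix~\ref{app:flow}.\end{IEEEproof}

\subsubsection{Constants}
Let $C_1=\max\{1,3/c\}$, where $c$ is given by Lemma~\ref{lem:tree} for $\eta=1/2$. Let $M=\lceil16/\theta^2\rceil$, and take an integer $s\ge24C_1$ for which Lemma~\ref{lem:force} holds. Then set, in this order,
\begin{gather*}
\varepsilon=\frac{\gamma c_0}{5\Lambda s^2},\qquad \Delta=\frac s\varepsilon,\qquad K=\max\Big\{s,\frac{32M\Delta^{2s}}{\varepsilon}\Big\},\\
s'=24C_1K,\qquad \eta=\min\Big\{\frac{c_0}{32C_1K},\frac{\varepsilon}{64C_1\Delta^{2s}}\Big\}.
\end{gather*}

\subsubsection{The first two rules}
Suppose that $m\ge C_1N\ell$. Apply Lemma~\ref{lem:tree} with parameter $1/2$. Some cluster has at least two nodes, so there is a tree edge $f$. We output $z_f$, and the total failure probability is at most $2N^{-3}$.

From now on $m<C_1N\ell$, so the total size of all nodes is at most $3C_1N$. Search all sets of at most $s'$ nodes for a forced pair. If there is one, output its value, which is correct. We assume below that there is none.

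\subsubsection{Cutting $H$ into pieces}
We proceed in three stages.
\begin{itemize}
\item[(i)] Apply Lemma~\ref{lem:tree} with parameter $\eta$.
\item[(ii)] Partition the clusters into $\phi$-expanders with $\phi=\Omega(\eta^2/\log^2m)$, cutting at most $\eta m$ further edges. Recursive spectral partitioning does this in polynomial time~\cite{KVV}.
\item[(iii)] While some part can be split into two sets of size at least $s$ with at most $M\ell$ edges between them, split it.
\end{itemize}
A set of size at least $s$ has a subset of size at least $s$ with at most $s$ nodes. Hence a split in (iii) can be found with $N^{O(s)}$ minimum cut computations. We call the final parts \emph{pieces} and denote their number by $N'$. Stage (iii) cuts at most $N'M\ell$ edges.

Next, greedily choose a maximal family of disjoint nonempty sets $S$ with at most $s'$ nodes and $|\partial S|<c_0\ell$. Call the nodes of these sets \emph{weak}. There are at most $s'\sqrt N$ weak nodes. By maximality, every nonempty set $S$ of at most $s'$ nodes, none of them weak, has $|\partial S|\ge c_0\ell$.

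We claim that $N'<N/K$. Suppose not. By counting, each of the following describes at most $N'/8$ pieces:
\begin{itemize}
\item the piece has size greater than $s'$;
\item it meets more than $16M\ell$ edges cut in (iii);
\item it meets at least $c_0\ell$ edges cut in (i) or (ii);
\item it contains a weak node.
\end{itemize}
Take a piece $A$ of none of these kinds. Then $|\partial A|\le17M\ell$, and every nonempty $S\subseteq A$ has $|\partial S|\ge c_0\ell$. In particular, $A$ meets an edge cut in (iii). It therefore arose from a split, and $\size(A)\ge s$. By Lemma~\ref{lem:force}, $A$ forces a pair. As $A$ has at most $s'$ nodes, this is a contradiction.

\subsubsection{Choosing the pair}
Call a node \emph{tame} if its size is less than $s$. Call it \emph{exposed} if at least $\varepsilon\ell$ of its edges leave its piece. Two tame nodes are \emph{linked} if at least $\varepsilon\ell$ parallel edges join them. A tame node has degree below $s\ell$, so it has at most $\Delta$ links. Let $B(u)$ be the set of nodes reachable from a tame node $u$ by fewer than $2s$ links. Then $|B(u)|\le\Delta^{2s}$. Call $u$ \emph{good} if it is tame and $B(u)$ contains no weak or exposed node.

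At most $N/8$ nodes are not tame. Since $N'<N/K$, the number of exposed nodes is at most
\[
\frac{2(2\eta C_1+M/K)N}{\varepsilon}\le\frac{N}{8\Delta^{2s}} .
\]
Each weak or exposed node lies in $B(u)$ for at most $\Delta^{2s}$ nodes $u$. Hence at least $N/2>N'$ nodes are good. We choose two good nodes $u,v$ in a common piece $A$. The bits have not been read so far.

A link at a node that is not exposed stays within its piece, so $B(u)\cup B(v)\subseteq A$. Let $T$ consist of $B(u)\cup B(v)$ and all neighbors of this set in $A$. Then $|T|=O(\ell)$.

\subsubsection{Rough labels from the bits}
Let $U\supseteq A$ be the expander from stage (ii). Consider disjoint sets $T_1,T_2\subseteq T$, each with at most $s$ nodes and size at least $s$. Since $A$ cannot be split, every cut of $H[U]$ separating them has more than $M\ell$ edges. Apply Lemma~\ref{lem:flow} to each such pair of sets, and let $R$ be the union of the resulting paths. Then $|R|=\ell^{O(1)}$.

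The set $U$ lies in one cluster. Let $\Theta$ be the union of the tree paths that join the root of this cluster to the nodes of $T$ and of $R$. This is a tree with $\ell^{O(1)}$ edges. By Lemma~\ref{lem:tree}, for a large enough constant $j$,
\[
\Pr(\text{at least $j$ estimates on $\Theta$ are wrong})\le|\Theta|^je^{-cjc_0\ell/4},
\]
which is at most $N^{-3}$. Call a labeling $y$ of the nodes of $\Theta$ a \emph{candidate} if $y_f\ne z_f$ for fewer than $j$ edges $f\in\Theta$. Let $\hat x$ be a candidate that maximizes $\sum_{e\in R}t_ey_e$.

Suppose that fewer than $j$ estimates on $\Theta$ are wrong. Then $x$ is a candidate, and $\hat x$ disagrees with $x$ on fewer than $2j$ edges of $\Theta$. The labelings with this last property form a list of $\ell^{O(1)}$ members, and the list does not depend on the bits. Consider a member that disagrees with $x$ on at least $F$ edges of $R$. By Hoeffding's inequality, it ties with or beats $x$ with probability at most $e^{-\theta^2F/2}\le N^{-4}$. So, except with a further probability $N^{-3}$, $\hat x$ disagrees with $x$ on fewer than $F$ edges of $R$.

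Split $T$ according to the sign of $\hat x_wx_w$. If both parts had size at least $s$, they would contain sets $T_1,T_2$ as above. Each of the $F$ paths between these sets would then contain a disagreeing edge, which is impossible. Thus, after replacing $x$ by $-x$ if necessary, the errors of $\hat x$ in $T$ have total size less than $s$. In particular, they are fewer than $s$ nodes, all tame.

\subsubsection{Correction by the scores}
Let $\mathcal S$ be the family of sets of at most $2s$ tame nodes that contain $u$ or $v$ and are connected by links. Each $S\in\mathcal S$ lies in $B(u)\cup B(v)$. We search for a labeling $y$ of $T$ that differs from $\hat x$ on fewer than $s$ nodes, all tame, and satisfies
\begin{equation}\label{eq:local}
a_y(E(S,A\setminus S))>0\quad\text{for all }S\in\mathcal S .
\end{equation}
We output $y_uy_v$. All edges in~\eqref{eq:local} have both ends in $T$.

A set $S\in\mathcal S$ has no weak or exposed node. Hence stability gives
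\begin{equation}\label{eq:margin}
a_x(E(S,A\setminus S))\ge\gamma c_0\ell-2s\varepsilon\Lambda\ell\ge\tfrac35\gamma c_0\ell .
\end{equation}
So $x$ qualifies, and the search succeeds.

Let $y$ be any labeling that qualifies, and let $Z$ be the set where it differs from $x$. Then $Z$ consists of fewer than $2s$ nodes, all tame. Suppose that $u\in Z$, and let $S\in\mathcal S$ be the set of nodes reachable from $u$ by links within $Z$. No node of $S$ is linked to $Z\setminus S$, so $|E(S,Z\setminus S)|\le s^2\varepsilon\ell$. On all other edges of $E(S,A\setminus S)$ we have $y_e=-x_e$. By~\eqref{eq:margin},
\[
a_y(E(S,A\setminus S))\le-\tfrac35\gamma c_0\ell+2\Lambda s^2\varepsilon\ell=-\tfrac15\gamma c_0\ell .
\]
This contradicts~\eqref{eq:local}. Thus $u\notin Z$, and likewise $v\notin Z$, so the output is correct.

The total failure probability is at most $3N^{-3}$, and every search takes polynomial time. If a search fails or a stated bound is violated, as may happen outside the good events, the procedure returns an arbitrary answer. \hfill$\blacksquare$

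\begin{remark}
The scores are strong enough to reach the limit, but they enter only through the single event~\eqref{eq:stable}. They can therefore be reused adaptively. The bits are weak, but they never influence which pair is merged, so they stay independent of $H$ throughout the ideal run. This division lets us iterate over arbitrarily many scales while paying the slack $\delta$ only once.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:hard}}\label{sec:pfhard}
By the Valiant--Vazirani theorem~\cite{VV}, it suffices to solve Boolean formulas that have exactly one satisfying assignment. We construct hyperedges with prescribed types, homogeneous or not, such that exactly one partition has these types. This partition will encode the assignment.

Represent a $k$-valued variable by $d$ nodes that form a homogeneous edge. Using these copies, one non-homogeneous edge imposes the constraint ``not all equal'' (NAE) on any set of between $2$ and $d$ variables.

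Suppose that $d\ge3$. Introduce $k$ pairwise unequal reference variables, and call two of their values $0$ and $1$. Inequality with the other references makes a variable Boolean. Negation is an inequality, and the clause $a\vee b$ is $\mathrm{NAE}(a,b,0)$. The gate $g=a\wedge b$ is expressed by $\neg g\vee a$, $\neg g\vee b$ and $\mathrm{NAE}(a,b,\neg g)$. We can thus encode the formula and require its output to be $1$, with every auxiliary variable determined by the inputs.

Suppose that $d=2$ and $k\ge3$. Satisfiability reduces to graph $3$-coloring so that solutions correspond bijectively to colorings, up to renaming of colors~\cite{Bar}. Add $k-3$ reference variables that are unequal to each other and to all nodes of that graph.

Now repeat each edge $C\log n$ times, for a large constant $C$. In the $\delta$-noisier model, with probability at least $1-1/n$, the total log-likelihood ratio of every repeated edge favors its true type. The hidden partition is then the unique ML solution, so $p_\delta\le1/n$. The weights can be simulated from the prescribed types alone. The assumed algorithm therefore finds the satisfying assignment, which can be verified. \hfill$\blacksquare$

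\section{Discussion}\label{sec:dis}

\subsection{Extensions}
The model of~\cite{ALS} specifies only the means of weights in $[0,1]$. Suppose that the two means on each edge are known and differ by at least $\tau$. Replace $W_e$ by a Bernoulli variable of mean $W_e$. Theorem~\ref{thm:main} then holds for all weight laws with these means, with $p_\delta$ computed for Bernoulli weights. Bernoulli weights are themselves allowed, so this is the right benchmark when only the means are known.

If $G$ is random, one applies Theorem~\ref{thm:main} conditionally on $G$. The theorem does not cover measurements whose strength $\tau$ vanishes with $n$, because our constants depend on $\tau$.

\subsection{Sharpness}
The slack $\delta$ does not affect the leading constants of the following two thresholds. Consider Example~\ref{ex:cbm}, where $1-e^{-I}=(\sqrt{1-\vartheta}-\sqrt\vartheta)^2$.

First, let each pair be measured independently with probability $\alpha_n$. For fixed $t>0$,
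\[
\ex\sum_Se^{-t|\partial S|}=\sum_{i=1}^{n-1}\binom ni\big(1-\alpha_n(1-e^{-t})\big)^{i(n-i)} .
\]
By Corollary~\ref{cor:cuts}, IC succeeds once $n\alpha_n(1-e^{-I})\ge(1+\epsilon)\log n$. This is the limit in~\cite{ALS,HWX} for $d=2$.

Second, let $G$ be an $n$-cycle with each edge repeated $w$ times, so that $\lambda=2w$. If $Iw\le(1-\epsilon)\log n$, then with high probability two of the repeated edges have a wrong majority, and ML fails. Hence the constant $2$ in Corollary~\ref{cor:cuts} is optimal. The same algorithm attains both limits, although the first is governed by single nodes and the second by long segments.

\section{Application}\label{sec:app}
The \emph{cut code} of a connected graph $G$ consists of the words $(x_e)_{e\in E}$ for $x\in\{\pm1\}^n$. Example~\ref{ex:cbm} is the transmission of this code over a binary symmetric channel. It is also a standard model of haplotype phasing from pairwise reads~\cite{CKST}. For a sequence of graphs, let $\vartheta^*$ be the supremum of the flip probabilities below $1/2$ at which the ML block error probability tends to zero.

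\begin{corollary}
For every sequence of cut codes and every $\vartheta<\vartheta^*$, a randomized polynomial-time decoder has vanishing block error probability at flip probability $\vartheta$.
\end{corollary}
\begin{IEEEproof}
Choose $\vartheta'>\vartheta$ at which ML succeeds, and choose $\delta$ with $\vartheta+\delta(1-2\vartheta)=\vartheta'$. By symmetry, $p_\delta(G,x)$ does not depend on $x$, so it tends to zero. Apply Theorem~\ref{thm:main}.
\end{IEEEproof}

\section{Conclusion}\label{sec:con}
For two groups and pairwise measurements, exact recovery can be achieved in polynomial time on every graph, at every noise level strictly below the information-theoretic limit. For larger edges or more groups, this fails unless $\mathsf{NP}=\mathsf{RP}$. Three questions remain.
\begin{itemize}
\item {\bf Running time:} Can the degree of the polynomial be made independent of $\delta$ and $\tau$?
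\item {\bf A formula for the limit:} For symmetric noise, is condition 1) of Corollary~\ref{cor:cuts} also necessary, with $1+\epsilon$ in place of $1-\epsilon$?
\item {\bf Random labels:} The partitions in Theorem~\ref{thm:hard} depend on the hypergraph. Does a barrier remain when the labels are uniformly random and independent of it?
\end{itemize}

\appendices

\section{Proofs of Lemmas~\ref{lem:split} and~\ref{lem:ml}}\label{app:split}
We drop the index $e$ and write $\sigma=x_e$. Let $\mu=(P^++P^-)/2$. There is a function $r$ with $|r|\le1$ such that $dP^\sigma=(1+\sigma r)\,d\mu$. Then $dP^\sigma_\delta=(1+\sigma(1-2\delta)r)\,d\mu$.

\subsection{Proof of Lemma~\ref{lem:split}}
Let $Q=\{r>0\}$, so that $P^+(Q)-P^-(Q)\ge\tau$. The function
\[
h=\frac{2\cdot\mathbf 1_Q-P^+(Q)-P^-(Q)}{P^+(Q)-P^-(Q)}
\]
satisfies $|h|\le2/\tau$ and has mean $\sigma$ under $P^\sigma$.

With probability $1-\delta$, set $W'=W$ and draw $t$ uniformly. Otherwise draw $W'\sim\mu$, and then draw $t$ with mean
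$\frac\theta\delta\big(h(W)+(1-\delta)r(W')\big)$,
which lies in $[-1,1]$. With respect to the product of $\mu$ and the uniform law, $(W',t)$ has density
\begin{multline*}
(1-\delta)(1+\sigma r)+\delta+\theta t\big(\sigma+(1-\delta)r\big)\\
=\big(1+\sigma(1-\delta)r\big)(1+\theta\sigma t).
\end{multline*}
This is the claimed product law. \hfill$\blacksquare$

\subsection{Proof of Lemma~\ref{lem:ml}}
Write $L=\log(dP_\delta^+/dP_\delta^-)$, which has the sign of $r$.

(a) Let $\rho=\delta/(2-\delta)$. Then $P^\sigma_\delta=(1-\rho)P^\sigma_{\delta/2}+\rho P^{-\sigma}$. So we obtain data from the $\delta$-noisier model by replacing each $W_e'$, independently with probability $\rho$, by a sample from $P_e^{-x_e}$. Since $rL\ge0$, Pinsker's inequality gives
\[
\int\sigma L\,dP^{-\sigma}\le\int\sigma L\,dP_\delta^{-\sigma}\le-2(1-2\delta)^2\tau^2=-\frac{2\gamma}{\rho}.
\]
Condition on scores that are not stable, and fix a set $S$ with $a_x(\partial S)<\gamma|\partial S|$. Necessarily $|\partial S|\ge1$. After the replacement, the log-likelihood ratio of $x$ against $x\oplus S$ is a sum of $|\partial S|$ independent terms in $[-\Lambda,\Lambda]$. Its mean is at most $\gamma|\partial S|-2\gamma|\partial S|$. By Hoeffding's inequality, it is nonpositive with probability at least $1-e^{-\gamma^2/(2\Lambda^2)}$. Hence
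\[
p_\delta(G,x)\ge\big(1-e^{-\gamma^2/(2\Lambda^2)}\big)\Pr(\text{the scores are not stable}).
\]

(b) If $G$ is disconnected, then $p_\delta=1$. Suppose that $G$ has $\lceil\sqrt N\rceil$ disjoint nonempty node sets, each with fewer than $c_0\log N$ boundary edges. Each is adjacent to fewer than $c_0\log N$ of the others. We can therefore select $\sqrt N/(c_0\log N+1)$ of them with pairwise disjoint boundaries.

In the $\delta$-noisier model, an edge has $\sigma L<0$ with probability at least $\delta P^{-\sigma}(\sigma r<0)\ge\delta\tau$. For each selected set, this happens on the whole boundary with probability at least $(\delta\tau)^{c_0\log N}=N^{-1/4}$. These events are independent, and each of them makes ML fail. So
\[
p_\delta\ge1-\exp\Big(-\frac{N^{1/4}}{c_0\log N+1}\Big),
\]
which exceeds $1/2$ for large $N$. \hfill$\blacksquare$

\section{Proof of Lemma~\ref{lem:tree}}\label{app:tree}
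In this appendix $C$ denotes absolute constants, and $D$ is a large integer.

\subsection{The estimator}
Draw disjoint uniformly random edge sets $E_0,E_1,\dots,E_B$ with $DN$ edges each, where
$B=\lfloor m/(DN)\rfloor-1\ge m/(3DN)$.
Put $\omega_e=2t_eV_e/\theta$, where the $V_e$ are independent and uniform on $[0,1]$. Then $\ex\,\omega_e=x_e$ and $|\omega_e|\le2/\theta$.

Let $\mathcal K$ be the set of positive semidefinite $N\times N$ matrices with unit diagonal. Write $X_e=X_{uv}$ for $e=uv$. For $b=1,\dots,B$, let $X^b$ minimize
\begin{equation}\label{eq:sdp}
\sum_{e\in E_b}(X_e-\omega_e)^2+D^{-1/2}\sum_{e\in E_0}X_e^2
\end{equation}
over $\mathcal K$. The entries on $E_b\cup E_0$ are unique. Computing them to accuracy $1/100$ suffices for what follows. For $f\in E_0$, let $z_f$ be the sign of $\sum_bX^b_f$.

Put $\zeta^b_e=1-x_eX^b_e\in[0,2]$. The map $X_{uv}\mapsto x_ux_vX_{uv}$ preserves $\mathcal K$, and the law of $(x_e\omega_e)_e$ does not depend on $x$. So the law of the $\zeta^b_e$ on $E_b\cup E_0$ does not depend on $x$ either. We may therefore take $x$ to be all ones, both in the analysis and in simulations. Define
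\[
\bar\zeta_f=\frac1B\sum_{b=1}^B\ex\big[\zeta_f^b\mid E_0,\dots,E_B\big],\qquad f\in E_0 .
\]

\subsection{Most edges have small bias}
Orient the edges arbitrarily. For any real coefficients $g_e$, Grothendieck's inequality gives
\[
\sup_{X\in\mathcal K}\Big|\sum_eg_eX_e\Big|\le2\max_{y,y'\in\{\pm1\}^N}\Big|\sum_{e=uv}g_ey_uy'_v\Big| .
\]
Apply Hoeffding's inequality, which also holds for sampling without replacement, to each of the $4^N$ pairs $(y,y')$. With $\xi_e=\omega_e-1$, we obtain
\begin{align}
\ex\sup_{X\in\mathcal K}\big|\avg_{E_b}X_e-\avg_{E(H)}X_e\big|&\le C/\sqrt D,\label{eq:g1}\\
\ex\sup_{X\in\mathcal K}\big|\avg_{E_b}\xi_e(1-X_e)\big|&\le C/(\theta\sqrt D).\label{eq:g2}
\end{align}
The bound~\eqref{eq:g1} also holds for $b=0$.

Comparing $X^b$ with the all-ones matrix in~\eqref{eq:sdp} gives
\[
\avg_{E_b}(\zeta^b_e)^2\le-2\avg_{E_b}\xi_e\zeta_e^b+D^{-1/2}.
\]
Use~\eqref{eq:g2}, then Cauchy--Schwarz, then~\eqref{eq:g1} for $E_b$ and for $E_0$. This yields
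\[
\ex\avg_{E_0}\bar\zeta_f\le\beta:=C\theta^{-1/2}D^{-1/4}.
\]
We may assume that $\beta$ also bounds the right side of~\eqref{eq:g1}. By Markov's inequality, with probability at least $1/2$ both $\avg_{E_0}\bar\zeta_f$ and the supremum in~\eqref{eq:g1} for $E_0$ are at most $4\beta$. Call such a draw \emph{favorable}.

\subsection{The clusters}
Estimate every $\bar\zeta_f$ to within $1/8$ from $O(\log N)$ simulations with synthetic bits. Let $\Gamma\subseteq E_0$ consist of the edges whose estimate is at most $1/4$. Then
\[
\{f:\bar\zeta_f\le1/8\}\subseteq\Gamma\subseteq\{f:\bar\zeta_f\le3/8\}.
\]
For a favorable draw, $\Gamma$ omits at most a fraction $32\beta$ of $E_0$.

In the graph with edge set $\Gamma$, grow a ball around a node until the number of its boundary edges is at most $\eta/2$ times the number of its internal edges. Remove the ball and repeat. Each growth step multiplies the number of internal edges by at least $1+\eta/2$, so the radii are $O(\eta^{-1}\log(DN))$. These balls are the clusters, and we take their breadth-first trees. They cut at most a fraction $\eta/2$ of $\Gamma$.

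The matrix with entry $1$ for two nodes in the same cluster and $0$ otherwise lies in $\mathcal K$. For a favorable draw, the clusters therefore cut at most a fraction $\eta/2+36\beta$ of all edges of $H$. This is at most $\eta$ once $D$ is large. The procedure checks this bound and redraws if it fails, at most $10\log N$ times. With enough simulations, the probability that all draws fail, or that some estimate is inaccurate, is at most $N^{-3}$.

\subsection{The tail bound}
Fix the sets $E_b$ and a nonempty $J\subseteq\Gamma$. Let
\[
Y=\frac{1}{B|J|}\sum_{b=1}^B\sum_{f\in J}\zeta_f^b ,
\]
so that $\ex Y\le3/8$. If all estimates on $J$ are wrong, then $Y\ge7/8$, even allowing for numerical error.

Minimizing~\eqref{eq:sdp} amounts to projecting $(\omega|_{E_b},0)$ onto the convex set
$\{(X|_{E_b},D^{-1/4}X|_{E_0}):X\in\mathcal K\}$.
Projections are $1$-Lipschitz, so $\omega|_{E_b}\mapsto X^b|_{E_0}$ is $D^{1/4}$-Lipschitz in the Euclidean norm. The sets $E_b$ are disjoint. By Cauchy--Schwarz, $Y$ is a Lipschitz function of $\omega$ with constant $D^{1/4}/\sqrt{B|J|}$.

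The variable $t_eV_e$ has density at least $1/4$ on $[-1,1]$, so its quantile function is $4$-Lipschitz. Hence $\omega_e$ can be written as an $(8/\theta)$-Lipschitz function of a standard Gaussian variable. Gaussian concentration~\cite{BLM} now gives
\[
\Pr\big(Y\ge\ex Y+\tfrac12\big)\le\exp\Big(-\frac{\theta^2B|J|}{512\sqrt D}\Big).
\]
Since $B\ge m/(3DN)$, the lemma follows. \hfill$\blacksquare$

\section{Proof of Lemma~\ref{lem:force}}\label{app:force}
Let $\mathcal Z$ be the family of sets $Z\subseteq A$ for which $x\oplus Z$ is consistent. It contains the empty set. We show that $|\mathcal Z|$ is bounded independently of $A$, and that its members cannot cut all edges inside $A$.

Let $y,y'$ be consistent labelings that differ exactly on $S\ne\emptyset$. Then $a_y(E(S,A\setminus S))=-a_{y'}(E(S,A\setminus S))$. Adding their two inequalities in Definition~\ref{def:forced} gives
\begin{equation}\label{eq:sep}
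\Lambda\nu(S)\ge\gamma|\partial S|\ge\gamma c_0\ell .
\end{equation}
Note that $0<\nu(A)=|\partial A|\le17M\ell$. So~\eqref{eq:sep} has two consequences.
\begin{itemize}
\item Every $Z\in\mathcal Z$ has $|\partial Z|\le\alpha\ell$, where $\alpha=17M\Lambda/\gamma$.
\item Under the probability measure $\nu/\nu(A)$ on $A$, distinct members of $\mathcal Z$ have a symmetric difference of measure at least $c_0/\alpha$.
\end{itemize}

Next we bound the VC dimension of $\mathcal Z$. Suppose that it shatters $2^i$ nodes. Then some $i$ members of $\mathcal Z$ divide $A$ into at least $2^i$ nonempty classes. Each class has at least $c_0\ell$ boundary edges. Each such edge lies in $\partial A$ or in the boundary of one of the $i$ members. Hence
\[
2^ic_0\le2i\alpha+17M .
\]
This bounds $i$, so the VC dimension is at most a constant $D_0$.

Haussler's bound~\cite{Hau} states that a family of VC dimension at most $D_0$, whose members are pairwise $\kappa$-separated in a probability measure, has at most $e(D_0+1)(2e/\kappa)^{D_0}$ members. Thus $|\mathcal Z|\le C_2$ for a constant $C_2$ that does not depend on $s$. At most $C_2\alpha\ell$ edges are cut by some member of $\mathcal Z$.

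Every node $w\in A$ has $\deg(w)\ge c_0\ell$, and $c_0<1$. Hence $\deg(w)\ge c_0\ell\size(w)/2$. The number of edges inside $A$ is therefore at least $(c_0s/2-17M)\ell/2$. For large $s$ this exceeds $C_2\alpha\ell$. Some edge $uv$ inside $A$ is then cut by no member of $\mathcal Z$, and all consistent labelings have $y_uy_v=x_ux_v$. \hfill$\blacksquare$

\section{Proof of Lemma~\ref{lem:flow}}\label{app:flow}
Give each edge of $H[U]$ capacity one, and augment a flow from $T_1$ to $T_2$ along shortest residual paths. Suppose that the current value is $f<F$, so that $f<M\ell/2$.

Let $S$ contain $T_1$ and avoid $T_2$, and put $q=|E(S,U\setminus S)|>2f$. The net flow out of $S$ is $f$. So at most $(q+f)/2\le3q/4$ of these $q$ edges carry flow outward, and at least $q/4$ can be traversed outward in the residual graph.

It follows that the residual ball around $T_1$ grows in volume by a factor $1+\phi/4$ in each step, until it meets $T_2$ or exceeds half of $\vol U$. The same holds for the ball grown backward from $T_2$. Two sets with more than half of the volume intersect. Hence there is an augmenting path of length $O(\phi^{-1}\log m)$.

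After $F$ augmentations, the flow is supported on $O(F\phi^{-1}\log m)$ edges, and it contains $F$ edge-disjoint paths from $T_1$ to $T_2$. \hfill$\blacksquare$

\end{document}
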